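\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathrsfs,enumitem}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{{\mathbb C}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\scrY}{{\mathscr Y}}
\newcommand{\scrK}{{\mathscr K}}
\newcommand{\scrV}{{\mathscr V}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\id}{{\rm id}}
\newcommand{\reg}{{\rm reg}}
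\newcommand{\eps}{\varepsilon}
\setlist[enumerate,1]{label={\rm(\arabic*)}}

\title[Symplectic varieties as unramified images of affine space]{Holomorphic symplectic varieties as unramified images of affine space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32Q45, 32Q56, 53C26 (primary); 14J42, 32E30, 32M17 (secondary)}
\keywords{Hyperk\"ahler manifold, symplectic variety, Lagrangian fibration, volume preserving map, Runge approximation, Oka manifold}

\begin{document}

\begin{abstract}
We prove that a Baire generic irreducible symplectic manifold with $b_2\geq 5$ is the image of a locally biholomorphic map from $\C^{2n}$ that pulls the holomorphic volume form back to the standard one. The same holds for the generic member of each polarized family, and for the regular locus of every primitive symplectic variety of dimension at least four with two Lagrangian fibrations. The main new ingredient is a Runge theorem for volume preserving holomorphic maps. The proof uses shears, thin tubes, and the recent solution of the SYZ conjecture.
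\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

According to Kobayashi's conjectures \cite{Ko76}, the intrinsic pseudometric and the intrinsic pseudovolume of a Calabi--Yau manifold should both vanish. A surjective holomorphic map from $\C^m$ would explain both. Since such a manifold $Y$ carries a holomorphic volume form $\Omega$, one can ask for more, namely for a surjective holomorphic map $F\colon\C^m\to Y$ with
\[
F^*\Omega=dz_1\wedge\cdots\wedge dz_m.
\]
We call holomorphic maps satisfying this equation \emph{unimodular}. They have no critical points. The universal covering of a torus is an example. If $Y$ is compact and simply connected, then $F$ cannot be a covering, and there is no obvious source of such maps.

This article deals with holomorphic symplectic varieties. Verbitsky \cite{Ver15,Ver17} showed that irreducible symplectic manifolds with $b_2\geq5$ are non-hyperbolic, and the bound on $b_2$ has since been removed \cite{OAI26c}. Kamenova--Lu--Verbitsky \cite{KLV14} and Kamenova--Lehn \cite{KL25} proved the vanishing of the Kobayashi pseudometric for $b_2\geq13$ and $b_2\geq7$, respectively. Both assumed the SYZ conjecture, which is now a theorem in the smooth case \cite{OAI26a,EM26}. Maps of maximal rank from $\C^m$ have mostly been studied for K3 surfaces. Buzzard--Lu \cite{BL00} constructed them for elliptic and Kummer surfaces. Xie--Zhao \cite{XZ26} showed that a Baire generic K3 surface is an Oka manifold, as are certain hyperk\"ahler fourfolds, and OpenAI \cite{OAI26b} proved this for every K3 surface. An Oka manifold is a holomorphic image of $\C^m$ by \cite{For17b}, but this gives no control over the critical locus, let alone over the Jacobian.

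Our aim is to construct surjective unimodular maps, in every dimension and for every deformation type with $b_2\geq5$. A symplectic form $\sigma$ in dimension $2n$ determines the volume form $\sigma^n$.

\begin{theorem}\label{theorem main}
Let $X$ be an irreducible symplectic manifold of dimension $2n$ with $b_2(X)\geq5$. Let $S$ be the Kuranishi space of $X$, or that of a pair $(X,L)$ with $L$ ample. Then for all $t$ in a dense $G_\delta$ subset of $S$, there is a surjective holomorphic map
\[
F\colon\C^{2n}\longrightarrow X_t\qquad\text{with}\qquad F^*\sigma_t^n=dz_1\wedge\cdots\wedge dz_{2n}.
\]
\end{theorem}

In particular, these manifolds are Oka. Moreover, each of their Ricci-flat K\"ahler metrics is described by a single entire solution of the equation $\det(u_{j\bar k})=1$; see Corollary~\ref{corollary oka}. A generic $X_t$ has no fibration at all, but we deduce the theorem from a statement about fibered varieties, which may be singular.

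\begin{theorem}\label{theorem fibered}
Let $X$ be a primitive symplectic variety of dimension $2n\geq4$ with two distinct Lagrangian fibrations. Then there is a surjective unimodular map $\C^{2n}\to X^\reg$.
\end{theorem}

Both results rest on the following Runge theorem. Theorem~\ref{theorem runge} is a slightly stronger version.

\begin{theorem}\label{theorem runge introduction}
Let $Y$ be a connected complex manifold of dimension $m\geq2$ with a holomorphic volume form. Suppose that every point outside a proper closed analytic subset lies in the image of a unimodular map $\C^m\to Y$. Then every unimodular map from a neighborhood of a closed polydisc to $Y$ is, on that polydisc, a uniform limit of surjective unimodular maps $\C^m\to Y$.
\end{theorem}

This is a volume preserving counterpart of the theorem of An--Du--Guo--Wang--Xie \cite{ADGWX26} that dominability outside a thin set implies the Oka property. For local biholomorphisms with target $\C^m$, see the recent preprint \cite{Imm26}.

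Let us also say what we do not prove. Theorem~\ref{theorem main} concerns a residual set of deformations, not all of them. For the manifolds whose period plane contains no rational vector, we obtain unimodular polydiscs of every radius around every point; see Corollary~\ref{corollary ergodic}. Our method says nothing about $b_2\leq4$. For $n\geq2$, it controls $F^*\sigma^n$ but not $F^*\sigma$.

\subsection{Outline of the argument}

As in \cite{KLV14,KL25}, we first treat fibered varieties and then deform. The birational arguments of \cite{KL25} are not available here: by Wu--Zhou \cite{WZ26}, a blowup of an abelian variety can have vanishing Kobayashi pseudometric and yet admit no map of maximal rank from $\C^m$. The following example shows what has to be done instead.

\begin{example}\label{example elliptic}
Let $f\colon X\to\P^1$ be an elliptic K3 surface with a section $s$ over $\C\subset\P^1$, and let $\xi$ be the Hamiltonian vector field of $f$ on $f^{-1}(\C)$. Up to sign, the map $(w,b)\mapsto\exp(w\xi)(s(b))$ is unimodular. It misses the fiber at infinity and the critical points of $f$. More seriously, when $X$ is deformed, only its restrictions to bounded sets are known to deform along with it. To reach a generic deformation, we must be able to enlarge an \emph{arbitrary} unimodular polydisc in an elliptic K3 surface. We can then alternate between enlarging the polydisc and moving to a nearby elliptic surface.
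\end{example}

To enlarge a polydisc, we use a polynomial automorphism with Jacobian one. It folds a large polydisc into the union of the given one and a thin tube around an annulus. We extend the map over radial spokes of this annulus and then over the sectors between them. This scheme comes from the proofs of the Oka property in \cite{OAI26b,ADGWX26}, and so does the use of polynomial cutoff functions in Section~\ref{section proofs}.

The new difficulty is the constraint on the Jacobian. In those articles, the map is made almost constant along the spokes, which a unimodular map cannot be to first order. We let it oscillate rapidly instead, so that its image stays small while its derivative does not. Gluing and deforming are arranged so that they change the Jacobian by a uniformly small amount, which one integration removes. The sectors are filled in using the flows along the fibers of the two Lagrangian fibrations.

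\subsection{Organization of the article}

Section~\ref{section symplectic} recalls the facts about symplectic varieties that we need and shows that doubly fibered manifolds are dense. Section~\ref{section unimodular} collects tools for gluing and deforming unimodular maps. The Runge theorem is proven in Section~\ref{section runge}, and Theorems~\ref{theorem main} and~\ref{theorem fibered} are proven in Section~\ref{section proofs}. Section~\ref{section applications} contains applications.

\subsection*{Conventions}
We write $\Delta_r^k$ for the \emph{closed} polydisc of radius $r$ around $0\in\C^k$, and $\Delta_r=\Delta_r^m$. We use the maximum norm on $\C^k$ and a complete Riemannian distance on each target manifold. A map is defined \emph{near} a compact set if it is defined on a neighborhood of that set. A \emph{volume form} is a nowhere vanishing holomorphic form of top degree. A holomorphic map between equidimensional manifolds with volume forms is \emph{unimodular} if it pulls back one form to the other. Locally uniform limits of unimodular maps are unimodular.

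\section{Holomorphic symplectic varieties}\label{section symplectic}

We refer to \cite[Section~2]{KL25} for the background used in this section. A \emph{primitive symplectic variety} is a normal compact K\"ahler variety $X$ with rational singularities and $H^1(X,\sO_X)=0$ whose reflexive $2$-forms are spanned by a form $\sigma$ that is symplectic on $X^\reg$. If $X$ is smooth and simply connected, it is an \emph{irreducible symplectic manifold}. The Beauville--Bogomolov--Fujiki form $q$ on $H^2(X,\Z)$ has signature $(3,b_2-3)$, and its restriction to $H^{1,1}(X,\R)$ has signature $(1,b_2-3)$. It satisfies the Fujiki relation $\int_X\alpha^{2n}=c\,q(\alpha)^n$ with $c>0$.

\subsection{Lagrangian fibrations}

A \emph{Lagrangian fibration} is a surjective morphism $f\colon X\to B$ with connected fibers onto a normal K\"ahler variety with $0<\dim B<2n$. By Matsushita's theorem, in the form given in \cite[Section~2.3]{KL25}, the base is projective of dimension $n$. Over a dense Zariski open subset of $B$, the variety $X$ is smooth and $f$ is a proper submersion whose fibers are complex tori. Two fibrations are \emph{distinct} if they do not have the same fibers.

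\begin{lemma}\label{lemma transverse}
If $f_1,f_2$ are distinct Lagrangian fibrations on $X$, then $(f_1,f_2)\colon X\to B_1\times B_2$ is a local biholomorphism outside a proper closed analytic subset.
\end{lemma}
\begin{proof}
Let $L_i$ be the pullback of an ample class on $B_i$. These classes are nef and isotropic. They are not proportional, since otherwise each fibration would contract the fibers of the other. Hence $q(L_1,L_2)>0$ and $\int_X(L_1+L_2)^{2n}>0$. The image of $(f_1,f_2)$ therefore has dimension $2n$.
\end{proof}

\subsection{Density of doubly fibered manifolds}

We need two deep results. The first is due to Amerik--Verbitsky. It combines their description of the K\"ahler cone \cite{AV15} with their bound on the squares of the classes defining its walls \cite{AV20}. The second is the SYZ theorem of OpenAI \cite{OAI26a} and Engel--Mauri \cite{EM26}.

\begin{theorem}\label{theorem inputs}
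Let $X$ be an irreducible symplectic manifold with $b_2(X)\geq5$.
\begin{enumerate}
\item There is an $N>0$, depending only on the deformation type of $X$, such that the K\"ahler cone of $X$ equals the positive cone whenever $\Pic(X)$ contains no class $z$ with $-N\leq q(z)<0$.
\item Every non-trivial nef line bundle $L$ with $q(L)=0$ is semiample, and so induces a Lagrangian fibration.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{proposition density}
Let $X$ and $S$ be as in Theorem~\ref{theorem main}. The points $t$ for which $X_t$ has two distinct Lagrangian fibrations are dense in $S$.
\end{proposition}
\begin{proof}
Put $\Lambda=H^2(X,\Z)$. By the local Torelli theorem, we may regard $\Def(X)$ as an open set of oriented positive planes in $\Lambda_\R$. For $h\in\Lambda$ with $q(h)>0$, let $S_h\subset\Def(X)$ be the locus of planes orthogonal to $h$. The union of the $S_h$ is dense, and $\Def(X,L)$ is one of them. So it suffices to prove density in each $S_h$.

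Let $e\in\Lambda$ be primitive and isotropic with $k=q(h,e)\neq0$, and let $M$ be the saturation of $\Z h+\Z e$. We claim that for $|k|$ large, $M$ contains no $z$ with $-N\leq q(z)<0$. Complete $e$ to a basis $e,g$ of $M$ and write $h=ag+be$. Then $a$ divides $q(h)$, so $q(h)M\subset\Z h+\Z e$. Writing $q(h)z=\alpha h+\beta e$, we get
\[
q(h)^2q(z)=\alpha\bigl(\alpha q(h)+2\beta k\bigr).
\]
If $-N\leq q(z)<0$, then $\beta\neq0$, and both factors on the right are non-zero integers of absolute value at most $Nq(h)^2$. This gives $2|k|\leq Nq(h)^2(1+q(h))$, proving the claim.

Now let $\Pi\in S_h$ and choose a non-zero isotropic vector $e_0\in\Pi^\perp$. Since $\Pi^\perp$ is hyperbolic and contains $h$, we have $q(h,e_0)\neq0$. By Meyer's theorem, the quadric $q=0$ has a rational point, so its rational points are dense in its real points. Choose pairwise distinct rational isotropic lines converging to $\R e_0$. For their primitive generators $e$, we have $|q(h,e)|\to\infty$, and the orthogonal projections of $\Pi$ to the corresponding spaces $M_\R^\perp$ converge to $\Pi$.

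The lattice $M^\perp$ has signature $(2,b_2-4)$ with $b_2-4\geq1$, so a very general positive plane in $M_\R^\perp$ defines a manifold with Picard lattice $M$. We thus find $t\in S_h$ arbitrarily close to $\Pi$ with $\Pic(X_t)=M$, where $M$ is as in the claim. The two isotropic lines of $M_\R$ are rational, being spanned by $e$ and $2kh-q(h)e$. By Theorem~\ref{theorem inputs}, both contain non-zero nef classes, and these induce two distinct Lagrangian fibrations.
\end{proof}

\section{Unimodular maps}\label{section unimodular}

In this section and the next, $Y$ is a connected complex manifold of dimension $m\geq2$ with a volume form $\Omega$. Besides subsets of $\C^m$ with the standard volume form, we use sources of the shape $P\times E$. Here $P\subset\C^{m-1}$ is a closed polydisc around $0$, the set $E\subset\C$ is compact, and the volume form is
\[
\mu=\lambda(\zeta)\,dv_1\wedge\cdots\wedge dv_{m-1}\wedge d\zeta
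\]
for a holomorphic function $\lambda$ without zeros near $E$.

\subsection{Gluing and deforming}

We begin with an elementary form of Moser's trick.

\begin{lemma}\label{lemma moser}
Let $\mu_\nu$ be volume forms converging uniformly to $\mu$ on a neighborhood of $P\times E$. On a smaller neighborhood, there are holomorphic maps $\delta_\nu\to\id$ with $\delta_\nu^*\mu_\nu=\mu$ for large $\nu$.
\end{lemma}
\begin{proof}
Write $\mu_\nu=J_\nu\mu$. The map that replaces the coordinate $v_1$ by $\int_0^{v_1}J_\nu\,dv_1$ pulls back $\mu$ to $\mu_\nu$ and tends to the identity. Let $\delta_\nu$ be its inverse.
\end{proof}

\begin{lemma}\label{lemma gluing}
Let $P\times E=A\cup B$, where $A,B$ are compact and $\overline{A\setminus B}\cap\overline{B\setminus A}=\emptyset$. Let $F_\nu$ and $G_\nu$ be unimodular maps to $Y$, defined on fixed neighborhoods of $A$ and $B$, respectively. Suppose that both sequences converge uniformly to the same map on a neighborhood of $A\cap B$. Then for large $\nu$, there are unimodular maps $H_\nu$ near $P\times E$ with
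\[
H_\nu=F_\nu\circ\alpha_\nu\ \text{ near }A,\qquad H_\nu=G_\nu\circ\beta_\nu\ \text{ near }B,
\]
where $\alpha_\nu\to\id$ and $\beta_\nu\to\id$ uniformly on fixed neighborhoods of $A$ and $B$.
\end{lemma}
\begin{proof}
The common limit is a local biholomorphism. So on a fixed smaller neighborhood of $A\cap B$, we have $F_\nu=G_\nu\circ\gamma_\nu$ with injective holomorphic maps $\gamma_\nu\to\id$. As $A\cup B$ has a basis of Stein neighborhoods, Forstneri\v c's splitting lemma \cite[Theorem~4.1]{For03} applies. It yields injective holomorphic maps $\alpha_\nu\to\id$ and $\beta_\nu\to\id$ on fixed neighborhoods of $A$ and $B$ with $\gamma_\nu\circ\alpha_\nu=\beta_\nu$ on a fixed neighborhood of $A\cap B$. Hence $F_\nu\circ\alpha_\nu$ and $G_\nu\circ\beta_\nu$ glue to a map on a fixed neighborhood of $P\times E$. This map pulls back $\Omega$ to $\alpha_\nu^*\mu$ near $A$ and to $\beta_\nu^*\mu$ near $B$. These forms converge to $\mu$, and we conclude by Lemma~\ref{lemma moser}.
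\end{proof}

Notice that no bound on $F_\nu$ or $G_\nu$ is needed away from $A\cap B$. If $F_\nu$ converges uniformly near a compact subset of $A$, then $H_\nu$ converges to the same limit on that subset, and likewise for $G_\nu$ and $B$.

\begin{lemma}\label{lemma deformation}
Let $\scrY\to S$ be a holomorphic submersion of complex manifolds whose fibers $Y_t$ carry a holomorphic family of volume forms $\Omega_t$. Let $F$ be a unimodular map to $Y_{t_0}$ defined near $\Delta_R$.
\begin{enumerate}
\item For $t$ near $t_0$, there is a continuous family of unimodular maps $F_t$ to $Y_t$, defined near $\Delta_R$, with $F_{t_0}=F$.
\item Let $\scrK\subset\scrY$ be compact with $\scrK\cap Y_{t_0}\subset F(\Int\Delta_R)$. Then every holomorphic map $G$ to a fiber $Y_t$ that is close enough to $F$ on $\Delta_R$ satisfies $\scrK\cap Y_t\subset G(\Int\Delta_R)$.
\end{enumerate}
\end{lemma}
\begin{proof}
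The graph of $F$ over an open polydisc $U\supset\Delta_R$ has a Stein neighborhood in $U\times\scrY$ by Siu's theorem \cite{Siu76}. By Cartan's Theorem~B, local coordinate vector fields of $S$ lift to vector fields on this neighborhood with zero $U$-component. Their flows deform $F$ to holomorphic maps into the nearby fibers, as in \cite[Section~2]{OAI26b}. The pullbacks of $\Omega_t$ are close to the standard form, and the correction in Lemma~\ref{lemma moser} depends continuously on $t$. This proves (1).

For (2), let $G_\nu\to F$ be maps to fibers $Y_{t_\nu}$, and let $y_\nu\in\scrK\cap Y_{t_\nu}$. A subsequence of the $y_\nu$ converges to some $F(z)$ with $z\in\Int\Delta_R$. As $F$ is biholomorphic near $z$, the inverse function theorem shows that $y_\nu\in G_\nu(\Int\Delta_R)$ for large $\nu$ in this subsequence.
\end{proof}

We will also use part (2) when $S$ is a point.

\subsection{Shears}

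The next two lemmas are variants of Anders\'en's theorem \cite{And90}; see also \cite{FR93}. Let $D\subset\C^l$ be a compact set of parameters $\zeta$, let $U\subset\C^k$ be an open polydisc with $k\geq2$, and let $\rho(\zeta,x)$ be holomorphic without zeros for $\zeta$ near $D$ and $x\in U$. An \emph{elementary field} is a vector field
\[
f(\zeta,x)\,\rho^{-1}\,\partial/\partial x_j,
\]
where $f$ is a polynomial in the $x_i$ with $i\neq j$ whose coefficients are holomorphic near $D$. For each $\zeta$, it preserves the form $\rho\,dx=\rho\,dx_1\wedge\cdots\wedge dx_k$.

\begin{lemma}\label{lemma shears}
Let $\xi_s$, $s\in[0,1]$, be a continuous family of holomorphic vector fields on $U$ that depend holomorphically on $\zeta$ near $D$ and preserve $\rho\,dx$. Suppose that the trajectories starting in a compact set $K\subset D\times U$ exist up to time $1$. Then the time-one map is a uniform limit on $K$ of finite compositions of time-one maps of elementary fields, with all trajectories involved staying in $D\times U$.
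\end{lemma}
\begin{proof}
By the Poincar\'e lemma with parameters, $\iota_{\xi_s}(\rho\,dx)=d\bigl(\sum_{i<j}H_{ij}\,\widehat{dx}_{ij}\bigr)$, where $\widehat{dx}_{ij}$ omits $dx_i$ and $dx_j$. Expanding $\rho H_{ij}$ in a Taylor series in $x$, we approximate $H_{ij}$ by finite sums of terms $ab/\rho$, where $a$ does not involve $x_i$ and $b$ does not involve $x_j$. The elementary fields $\xi'=a\rho^{-1}\partial/\partial x_i$ and $\xi''=b\rho^{-1}\partial/\partial x_j$ satisfy
\[
\iota_{[\xi',\xi'']}(\rho\,dx)=d\,\iota_{\xi'}\iota_{\xi''}(\rho\,dx)=\pm d\bigl(ab\rho^{-1}\,\widehat{dx}_{ij}\bigr).
\]
So each $\xi_s$ is a locally uniform limit of sums of brackets of elementary fields. Now freeze $\xi_s$ on short time intervals and apply the product formulas for the flows of sums and of brackets; see \cite[Section~4.8]{For17a}. The resulting trajectories are uniformly close to those of $\xi_s$.
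\end{proof}

\begin{lemma}\label{lemma automorphisms}
Let $k\geq2$, and let $g_b\colon(\C^k,0)\to(\C^k,0)$ be unimodular germs with $dg_b(0)=\id$, depending holomorphically on $b$ near $0\in\C^l$. Let $Q\subset\C^k\setminus\{0\}$ be compact and convex, possibly empty. Then for some $\delta>0$, there are unimodular automorphisms $g_{b,\nu}$ of $\C^k$, holomorphic in $b$ near $\Delta_\delta^l$, that converge to $g_b$ on $\Delta_\delta^k$ and to the identity on $Q$, uniformly in $b\in\Delta^l_\delta$.
\end{lemma}
\begin{proof}
The isotopy $z\mapsto s^{-1}g_b(sz)$ joins the identity to $g_b$. It is generated by divergence free fields defined near a small polydisc disjoint from $Q$, and the trajectories of a smaller polydisc stay inside that one. Extend these fields by zero near $Q$. A union of two disjoint compact convex sets is polynomially convex. Approximating the functions $H_{ij}$ of the previous proof by polynomials, we therefore approximate the fields by divergence free polynomial fields. Apply Lemma~\ref{lemma shears} with $\rho=1$ and $U$ large. In this case, the flows of elementary fields are automorphisms of $\C^k$.
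\end{proof}

\section{Thin tubes and the Runge theorem}\label{section runge}

\subsection{Flexible points and tube maps}

\begin{definition}
A unimodular map to $Y$, defined near a compact set $K\subset\C^m$, is \emph{extendable on $K$} if for all large $R$ it is a uniform limit on $K$ of unimodular maps defined near $\Delta_R$. A point $y\in Y$ is \emph{flexible} if some unimodular map sending $0$ to $y$ is extendable on $\Delta_\delta$ for some $\delta>0$.
\end{definition}

Every point in the image of a unimodular map $\C^m\to Y$ is flexible. If $F$ is any unimodular map and $F(z_0)$ is flexible, then $F$ is extendable on a small polydisc around $z_0$. Indeed, two unimodular germs at the same point of $Y$ differ by an affine unimodular map and a germ as in Lemma~\ref{lemma automorphisms}.

A \emph{tube map} is a holomorphic map to $\C^m$, defined near $P\times E$, of the form
\begin{equation}\label{eq tube}
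\theta(v,\zeta)=\bigl(c(\zeta)+T(\zeta)v,\ a(\zeta)\bigr),\qquad a'\det T=\lambda,
\end{equation}
where $T$ is a diagonal matrix of size $m-1$. Tube maps are unimodular. A \emph{special pair} consists of compact sets $D\subset D'$ in $\C$ for which some homeomorphism $D'\to[0,2]\times[0,1]$ carries $D$ onto $[0,1]^2$.

\begin{definition}\label{definition tame}
A unimodular map $F$ to $Y$ is \emph{tame} at $z_0\in\C^m$ if $z_0$ has an open neighborhood $V$ with the following property. For every special pair $D\subset D'$, every $P$, every $\lambda$ without zeros near $D'$, and every tube map $\theta$ near $P\times D$ with $\theta(P\times D)\subset V$, the map $F\circ\theta$ is a uniform limit on $P\times D$ of unimodular maps defined near $P\times D'$.
\end{definition}

\begin{lemma}\label{lemma tame}
If $F(z_0)$ is flexible, then $F$ is tame at $z_0$.
\end{lemma}
\begin{proof}
Let $V$ be the interior of a polydisc around $z_0$ on which $F$ is extendable. Given $\theta$, use Runge's theorem to approximate $c$ and the logarithms of the entries of $T$ by polynomials near $D$. Recover $a$ from \eqref{eq tube} by integration on a simply connected neighborhood of $D'$. This approximates $\theta$ by a tube map $\theta'$ defined near $P\times D'$. Compose it with an approximation of $F$ defined near a polydisc containing $\theta'(P\times D')$.
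\end{proof}

\subsection{Enlarging a polydisc}

The following is the central step.

\begin{proposition}\label{proposition enlarging}
Let $0<s<r$, and let $F$ be a unimodular map to $Y$ defined near $\Delta_r$. If $F$ is tame at every point of the torus $\mathbb T=\{|z_1|=\cdots=|z_m|=r\}$, then $F$ is extendable on $\Delta_s$.
\end{proposition}
\begin{proof}
Fix $R>s$ and $s<r_0<r_1<r$. Choose $0<\eta<1/4$ such that $r_1<r-4\eta$, the map $F$ is defined near $\Delta_{r+4\eta}$, and every polydisc of radius $8\eta$ centered on $\mathbb T$ lies in a neighborhood $V$ as in Definition~\ref{definition tame}.

\smallskip\noindent\emph{Step 1: Folding.}
For positive integers $N,M$, define a unimodular automorphism $\psi\colon w\mapsto z$ of $\C^m$ by
\begin{align*}
u_m&=w_m,& u_j&=w_j+(u_{j+1}/r_0)^N\quad(j=m-1,\ldots,1),\\
z_1&=u_1,& z_j&=u_j+(z_{j-1}/r)^M\quad(j=2,\ldots,m).
\end{align*}
As $N,M\to\infty$, it converges uniformly to the identity on $\Delta_s$. So it suffices to approximate $F\circ\psi$ on $\Delta_s$ by unimodular maps near $\Delta_R$, for $N$ large and $M$ large in terms of $N$.

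From now on, let $w\in\Delta_{R+1}$. If $|u_j|\leq r+1$, then $|u_{j+1}/r_0|^N\leq R+r+1$. For large $N$, it follows by induction that
\begin{equation}\label{eq first folding}
|u_1|\leq r+1\quad\Longrightarrow\quad |u_j|\leq r_1\ \text{ for all }j\geq2.
\end{equation}
Fix such an $N$, and let $R_1$ be a bound for all $|u_j|$ on $\Delta_{R+1}$. Put $\varkappa=r_1/(r-4\eta)<1$. We claim that for large $M$,
\begin{align}
|z_m|\leq r+4\eta\quad&\Longrightarrow\quad z\in\Delta_{r+4\eta},\label{eq body}\\
|z_m|\geq r-4\eta\quad&\Longrightarrow\quad z_1\cdots z_m\neq0\ \text{ and }\ |u_j|\leq\varkappa|z_j|\ \text{ for all }j\geq2.\label{eq outside}
\end{align}
The first implication follows by descending induction from $|z_{j-1}/r|^M\leq|z_j|+R_1$. For the second, suppose first that $|z_1|\leq r+1$. By \eqref{eq first folding}, the inequality $|z_j|\geq r-4\eta$ gives $|z_{j-1}/r|^M\geq r-4\eta-r_1>0$ and hence $|z_{j-1}|\geq r-4\eta$. So all $|z_j|$ are at least $r-4\eta$, and the assertion follows from \eqref{eq first folding}. If instead $|z_1|>r+1$, then ascending induction gives
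\[
|z_j|\geq(1+1/r)^M-R_1\geq\max(r+1,R_1/\varkappa)\quad\text{for all }j\geq2.
\]

\smallskip\noindent\emph{Step 2: The outer part is a thin tube.}
Let $W=\{w\in\Int\Delta_{R+1}:|z_m|>r-4\eta\}$. By \eqref{eq outside}, the functions $\ell_j=\log r+\log(1-u_j/z_j)$, $j\geq2$, are holomorphic on $W$ and bounded independently of $M$. They satisfy $(z_{j-1}/r)^M=(z_j/r)e^{\ell_j}$. Put
\[
p_j=\sum_{i>j}M^{j-i}\ell_i,\qquad \zeta=(z_1/r)e^{-p_1},\qquad v_j=e^{p_j}-1.
\]
Then $p_m=0$ and $Mp_{j-1}=\ell_j+p_j$, whence $z_j=r\zeta^{M^{j-1}}e^{p_j}$ by induction. In other words, $\psi=\theta_0\circ\kappa$ on $W$, where $\kappa=(v_1,\ldots,v_{m-1},\zeta)$ and
\[
\theta_0(v,\zeta)=\Bigl(r\zeta(1+v_1),\ r\zeta^M(1+v_2),\ \ldots,\ r\zeta^{M^{m-2}}(1+v_{m-1}),\ r\zeta^{M^{m-1}}\Bigr).
\]
This is a tube map on $\C^{m-1}\times\C^*$, with data $c_0,T_0,a_0$, for the monomial $\lambda:=a_0'\det T_0$. We use this $\lambda$ from now on. Then $\kappa$ is unimodular, and $a_0(\zeta)=z_m$ on $W$.

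Let $P=\Delta^{m-1}_{\eta/r}$ and $P'=\Delta^{m-1}_{\eta/(2r)}$. Since $v_j=O(1/M)$, we can fix $M$ so large that $v\in P'$ on $W$. Choose $L>1$ with $|\zeta|\leq L$ on $W$, and consider the annuli
\begin{gather*}
C=\{r-4\eta\leq|a_0|\leq r\},\qquad C'=\{r-3\eta\leq|a_0|\leq r-\eta\},\\
E=\{|a_0|\geq r-3\eta,\ |\zeta|\leq L\}.
\end{gather*}
The outer boundary of $C$ is the unit circle, and $\theta_0(P\times C)\subset\Delta_{r+\eta}$. In Steps~3 and~4, we prove the following.
\begin{equation}\label{eq tube claim}
\text{$F\circ\theta_0$ is a uniform limit on $P'\times C'$ of unimodular maps $G_\nu$ defined near $P'\times E$.}
\end{equation}

\smallskip\noindent\emph{Step 3: Spokes.}
Choose equally spaced points $\zeta_1,\ldots,\zeta_k$ on the unit circle, indexed cyclically. Let $C_i$ be the part of $C$ between the rays through $\zeta_i$ and $\zeta_{i+1}$. For large $k$, the set $\theta_0(P\times C_i)$ lies within distance $6\eta$ of the point $\theta_0(0,\zeta_i)\in\mathbb T$. Let $I_i$ be the segment from $\zeta_i$ to $(L+1)\zeta_i$, and put $\Sigma=C\cup I_1\cup\cdots\cup I_k$. For a real number $\omega$, extend $c_0,T_0,a_0$ continuously from $C$ to $\Sigma$ by setting, on $I_i$,
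\[
c=c_0(\zeta_i),\qquad T=T_0(\zeta_i)\diag\bigl(e^{\sqrt{-1}\,\omega(|\zeta|-1)},1,\ldots,1\bigr),\qquad a=a_0(\zeta_i)+\int_{\zeta_i}^\zeta\frac{\lambda\,d\zeta}{\det T}.
\]
Integration by parts shows that the integral is $O(1/\omega)$. Fix $\omega$ so large that it is smaller than $\eta$ in absolute value.

By Mergelyan's theorem, we can approximate $c$ and the entries of $T$ uniformly on $\Sigma$ by Laurent polynomials. For the new $T$, the form $\lambda\,d\zeta/\det T$ is holomorphic near $\Sigma$, and its period $2\pi\sqrt{-1}\,\eps$ along the unit circle is as small as we like. The function $\lambda/\det T-\eps/\zeta$ then has no zeros near $\Sigma$, and it has a primitive there that is close to $a$. Take this primitive as the new $a$, and adjust the first entry of $T$ slightly so that $a'\det T=\lambda$. We obtain a tube map $\theta$ near $P\times\Sigma$ that is arbitrarily close to $\theta_0$ on $P\times C$. It maps $P\times\Sigma$ into $\Int\Delta_{r+4\eta}$, and it maps $P\times(I_i\cup C_i\cup I_{i+1})$ into the open polydisc of radius $8\eta$ around $\theta_0(0,\zeta_i)$.

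\smallskip\noindent\emph{Step 4: Sectors.}
Fix $\theta$, and let $d(\zeta)$ be the angular distance from $\zeta$ to the nearest ray through one of the $\zeta_i$. Let $D_i'$ be the part of $\{|a_0|\geq r-\eta,\ |\zeta|\leq L+1\}$ between the rays through $\zeta_i$ and $\zeta_{i+1}$. For small $\gamma>0$, consider the U-shaped set
\[
D_i=\{\zeta\in D_i':\ |a_0|\leq r\ \text{ or }\ d\leq3\gamma\}.
\]
Then $D_i\subset D_i'$ is a special pair. If $\gamma$ is small enough, $\theta$ is defined near $P\times D_i$ and maps this set into the two polydiscs just mentioned. By tameness, $F\circ\theta$ is a uniform limit on $P\times D_i$ of unimodular maps defined near $P\times D_i'$. Put
\begin{align*}
E_A&=\{\zeta\in E:\ |a_0|\leq r-\eta/4\ \text{ or }\ d\leq2\gamma\},\\
E_B&=\{\zeta\in E:\ |a_0|\geq r-\eta/2\ \text{ and }\ d\geq\gamma\}.
\end{align*}
These sets cover $E$, and their differences have disjoint closures. The set $E_B$ has one component in the interior of each $D_i'$, and this component meets $E_A$ inside the interior of $D_i$. We apply Lemma~\ref{lemma gluing} to the constant sequence $F\circ\theta$ near $P'\times E_A$ and to the approximating maps near $P'\times E_B$. As $C'\subset E_A$, and as $\theta$ was arbitrarily close to $\theta_0$, this proves \eqref{eq tube claim}.

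\smallskip\noindent\emph{Step 5: Conclusion.}
Let
\[
A=\{w\in\Delta_R:|z_m|\leq r-3\eta/2\},\qquad B=\{w\in\Delta_R:|z_m|\geq r-5\eta/2\}.
\]
The map $F\circ\psi$ is defined near $A$ by \eqref{eq body}. The maps $G_\nu\circ\kappa$ are unimodular on the fixed neighborhood $W\cap\{|z_m|>r-3\eta\}$ of $B$. Near $A\cap B$, they converge to $F\circ\theta_0\circ\kappa=F\circ\psi$. By Lemma~\ref{lemma gluing}, the map $F\circ\psi$ is a uniform limit on $A\supset\Delta_s$ of unimodular maps defined near $\Delta_R$.
\end{proof}

\subsection{Approximation by surjective maps}

The next theorem contains Theorem~\ref{theorem runge introduction}.

\begin{theorem}\label{theorem runge}
Suppose that every point of $Y$ outside a proper closed analytic subset $Z$ is flexible. Then every unimodular map to $Y$ defined near a closed polydisc $K\subset\C^m$ is a uniform limit on $K$ of surjective unimodular maps $\C^m\to Y$.
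\end{theorem}
\begin{proof}
\emph{Step 1: Approximation by entire maps.}
Let $y\in Z$, and choose a unimodular chart centered at $y$. By the Weierstrass preparation theorem, after a unimodular linear change of coordinates, there is a small polydisc around $0$ whose distinguished boundary misses $Z$. A diagonal matrix of determinant one makes its radii equal. By Lemma~\ref{lemma tame} and Proposition~\ref{proposition enlarging}, the point $y$ is flexible.

Hence every unimodular map to $Y$ is tame everywhere. Any closed polydisc is carried to some $\Delta_s$ by an affine unimodular map. So Proposition~\ref{proposition enlarging} shows that a unimodular map defined near a closed polydisc is extendable on it. Applying this to an exhaustion of $\C^m$, with summable errors, we approximate the given map by unimodular maps $\C^m\to Y$.

\smallskip\noindent\emph{Step 2: Adding one cell to the image.}
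A \emph{cell} is a set $G(Q)$, where $G$ is an injective unimodular map on an open polydisc $Q^+$ and $Q\subset Q^+$ is a closed polydisc. Let $F\colon\C^m\to Y$ be unimodular, and suppose that its image meets $G(Q)$. We claim that $F$ can be approximated on any compact set $K$ by entire unimodular maps whose images contain $G(Q)$.

By Liouville's theorem, the connected set $F(\C^m)$ is not contained in $G(Q)$. So $F(z_0)\in G(Q^+\setminus Q)$ for some $z_0=(z_0',z_{0,m})$. After an affine unimodular change of the coordinates of $G$, we have $G(0)=F(z_0)$ and $dG(0)=dF(z_0)$. The set $Q$ then has a compact convex neighborhood $Q'\subset Q^+\setminus\{0\}$. By Step~1, $G$ is a locally uniform limit on $Q^+$ of entire unimodular maps. We compose these with the automorphisms that Lemma~\ref{lemma automorphisms} provides for the germ $G^{-1}\circ F(z_0+\cdot\,)$ and the set $Q'$. After translating by $z_0$, we get entire unimodular maps $G_\nu$ such that, for some $\delta>0$,
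\begin{equation}\label{eq two limits}
G_\nu\to F\ \text{ on }z_0+\Delta_\delta,\qquad G_\nu\to G(\,\cdot-z_0)\ \text{ on }z_0+Q'.
\end{equation}

Choose $R$ with $K\cup(z_0+Q')\subset\Int\Delta_R$, and put $P=\Delta_R^{m-1}$. Let $D_0,D_1\subset\C$ be the closed discs of radius $R$ around $0$ and $4R$. Let $E$ be the closed disc of radius $4R$ around $2R$, and let $I$ be its vertical diameter. We construct an entire tube map $\theta$, with $\lambda=1$, such that
\begin{equation}\label{eq neck}
\theta\text{ is close to }\id\text{ on }P\times D_0,\qquad \theta(P\times I)\subset z_0+\Int\Delta_\delta,\qquad \theta(\Int(P\times D_1))\supset z_0+Q'.
\end{equation}
The set $\Sigma=D_0\cup[R,3R]\cup I\cup D_1$ has connected complement. We define continuous functions $b$ and $c$ on it and put $a=\int_0^\zeta e^b\,d\zeta$ and $T=e^{-b/(m-1)}\id$. Let $b=0$ on $D_0$. On $I$, let $b=b_0+\sqrt{-1}\,\omega\operatorname{Im}\zeta$, taking first $b_0$ and then $\omega$ large and positive, so that $T$ is small and $a$ has small oscillation on $I$. An immersed arc in $\C$ can have any prescribed endpoints and non-zero end velocities. So $b$ extends over $[R,3R]$, and by a constant in $2\pi\sqrt{-1}\,\Z$ over $D_1$, in such a way that $a(2R)=z_{0,m}$ and $a=\zeta-4R$ on $D_1$. Let $c$ equal $0$ on $D_0\cup D_1$ and $z_0'$ on $I$. With these data, formula \eqref{eq tube} gives the identity on $P\times D_0$ and an affine isomorphism $P\times D_1\to\Delta_R$. Approximating $b$ and $c$ by polynomials using Mergelyan's theorem yields \eqref{eq neck}.

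For small $\gamma>0$, let $A$ and $B$ be the parts of $P\times E$ where $\operatorname{Re}\zeta\leq2R+\gamma$ and $\operatorname{Re}\zeta\geq2R-\gamma$, respectively. By \eqref{eq two limits} and \eqref{eq neck}, Lemma~\ref{lemma gluing} applies to $F\circ\theta$ near $A$ and $G_\nu\circ\theta$ near $B$. The glued maps converge to $F\circ\theta$ on $K$. On $\Int(P\times D_1)\cap\theta^{-1}(z_0+\Int Q')$, they converge locally uniformly to a local biholomorphism whose image contains $G(Q)$. For large $\nu$, they therefore map $\Int(P\times E)$ onto a set containing $G(Q)$. Applying Step~1 to the polydisc $P\times E$, and using Lemma~\ref{lemma deformation}(2), proves the claim.

\smallskip\noindent\emph{Step 3: Surjectivity.}
Start with an entire map from Step~1. As $Y$ is connected, it is the union of a sequence of cells such that the first meets the image of this map and each later one meets an earlier one. Add these cells to the image one at a time using Step~2, approximating on larger and larger polydiscs. If the errors decrease fast enough, the maps converge, and by Lemma~\ref{lemma deformation}(2) each cell remains in the image of the limit.
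\end{proof}

\section{Unimodular maps onto holomorphic symplectic varieties}\label{section proofs}

It remains to produce flexible points. A torus fibration gives unimodular maps that are entire in the fiber directions only. The following proposition combines two such fibrations.

\begin{proposition}\label{proposition two fibrations}
Let $Y$ be a complex manifold of dimension $m=2n\geq4$ with a volume form $\Omega$, and let $y\in Y$. Suppose that for $i=1,2$, there is a proper holomorphic submersion $f_i$ on an open neighborhood of $y$ whose fibers are $n$-dimensional complex tori. If $(f_1,f_2)$ is a local biholomorphism at $y$, then $y$ is flexible.
\end{proposition}
\begin{proof}
Choose coordinates centered at $y$ such that $f_1=(x_1,\ldots,x_n)$ and $f_2=(x_{n+1},\ldots,x_m)$, and write $\Omega=\rho\,dx_1\wedge\cdots\wedge dx_m$. For $j<m$, replacing $x_j$ by $\int_0^{x_j}\rho\,dx_j$ gives coordinates $z$ in which $\Omega$ is standard. Let $\varphi_j$ be the corresponding unimodular map from a neighborhood of $0\in\C^m$ to $Y$. In this chart,
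\begin{equation}\label{eq chart}
z_i=x_i\quad(i\neq j),\qquad \partial/\partial z_j=\rho^{-1}\partial/\partial x_j.
\end{equation}

\smallskip\noindent\emph{Step 1: Completing the charts in the fiber directions.}
We claim that for some $\delta>0$, each $\varphi_j$ is a uniform limit on $\Delta_\delta$ of unimodular maps $\Phi_{j,\nu}$ defined on $\C^n\times\Delta_\delta^n$ if $j\leq n$, and on $\Delta_\delta^n\times\C^n$ if $j>n$.

By symmetry, suppose $j\leq n$, and write $z=(w,b)\in\C^n\times\C^n$. Then $f_2(\varphi_j(w,b))=b$. The vectors $\partial\varphi_j/\partial w_i(0,b)$ extend to translation invariant vector fields $\xi_i$ on the fibers of $f_2$. These depend holomorphically on $b$, since the direct image of the relative tangent bundle is locally free and commutes with base change. The map
\[
\Theta(w,b)=\exp(w_1\xi_1+\cdots+w_n\xi_n)\bigl(\varphi_j(0,b)\bigr)
\]
is defined for all $w\in\C^n$. For fixed $b$, its Jacobian descends to a holomorphic function on the compact fiber and is thus constant. Since $\Theta$ and $\varphi_j$ agree to first order along $w=0$, the map $\Theta$ is unimodular, and $\varphi_j(w,b)=\Theta(g_b(w),b)$ with $g_b$ as in Lemma~\ref{lemma automorphisms}. As $n\geq2$, we can take $\Phi_{j,\nu}(w,b)=\Theta(g_{b,\nu}(w),b)$.

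\smallskip
Let $U$ be an open polydisc around $y$ in the coordinates $x$ such that $\varphi_j^{-1}(U)\subset\Int\Delta_\delta$ for all $j$. Put $\varphi=\varphi_{m-1}$, and let $V$ be an open polydisc around $0$ with $2V\subset\varphi^{-1}(U)$. We will verify the condition in Definition~\ref{definition tame} for $\varphi$ and $V$. Then $\varphi$ is tame at every point of $V$, and $y$ is flexible by Proposition~\ref{proposition enlarging}.

So let $D\subset D'$, $P$, $\lambda$, and $\theta=(c+Tv,a)$ be given. Let $\tau\colon D'\to[0,2]$ be the first component of a homeomorphism as in the definition of a special pair. For small $\eps>0$, put $D^+=\tau^{-1}[0,1+\eps]$. Then $\theta$ is defined near $P\times D^+$ and maps this set into $V$.

\smallskip\noindent\emph{Step 2: Reduction to a model tube by shears.}
Write $T=\diag(T_1,\ldots,T_{m-1})$. For $i\leq m-2$, let $T_i^*$ be the constant $\max_{D^+}|T_i|$, and write $T_i=T_i^*e^{\gamma_i}$ with $\gamma_i$ holomorphic near $D^+$. Put $\gamma_{m-1}=-\sum_{i\leq m-2}\gamma_i$ and $T^*_{m-1}=T_{m-1}e^{-\gamma_{m-1}}$. On $D^+$, we have $\operatorname{Re}\gamma_i\leq0$ for $i\leq m-2$, and so $|T^*_{m-1}|\leq|T_{m-1}|$. With $\Gamma=\diag(\gamma_i)$, the tube maps
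\[
\theta^s(v,\zeta)=\bigl(sc+T^*e^{s\Gamma}v,\ a\bigr),\qquad s\in[0,1],
\]
join $\theta^*:=(T^*v,a)$ to $\theta$. The $i$-th entry of $T^*e^{s\Gamma}$ is bounded on $D^+$ by $\max_{D^+}|T_i|$. Hence $\theta^s(P\times D^+)\subset2V$.

For fixed $\zeta$, this isotopy is generated by the divergence free affine field $c+\Gamma(z'-sc)$ on the hyperplane $z_m=a(\zeta)$. The chart $\varphi$ transports it to a field on the whole slice $U\cap\{x_m=a(\zeta)\}$ that preserves $\rho\,dx_1\wedge\cdots\wedge dx_{m-1}$. We apply Lemma~\ref{lemma shears} with $k=m-1$ and parameter $\zeta\in D^+$. It gives unimodular maps $G_0,\ldots,G_N$, defined near $P\times D^+$ and with values in $U$, such that $G_N=\varphi\circ\theta^*$, the map $G_0$ is as close as we like to $\varphi\circ\theta$, and each $G_{k-1}$ arises from $G_k$ by the time-one map of an elementary field. All of them satisfy $x_m\circ G_k=a(\zeta)$. By \eqref{eq chart}, for $1\leq k\leq N$, there is an index $j=j_k<m$ such that
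\[
G_k=\varphi_j\circ g_k,\qquad G_{k-1}=\varphi_j\circ\bigl(g_k+h_k(\zeta,g_k)\,e_j\bigr).
\]
Here $e_j$ is the $j$-th basis vector, and $h_k$ is a polynomial in the $z_i$ with $i\neq j,m$ whose coefficients are holomorphic near $D^+$.

\smallskip\noindent\emph{Step 3: Undoing the shears one at a time.}
Choose disjoint non-degenerate closed intervals $J_0<\cdots<J_N$ in $(1,1+\eps)$. Put $C_k=\tau^{-1}(J_k)$ and
\begin{gather*}
Z_0=\tau^{-1}[0,\max J_0],\qquad Z_{N+1}=\tau^{-1}[\min J_N,2],\\
Z_k=\tau^{-1}[\min J_{k-1},\max J_k]\quad(1\leq k\leq N).
\end{gather*}
These sets cover $D'$. Consecutive ones meet in $Z_k\cap Z_{k+1}=C_k$, and the others are disjoint. We define a sequence of unimodular maps on a fixed neighborhood of each $P\times Z_k$.

Near $P\times Z_0$, take the constant sequence $G_0$. For $1\leq k\leq N$, Runge's theorem gives polynomials $\chi_\nu(\zeta)$ converging to $1$ near $C_{k-1}$ and to $0$ near $C_k$. Near $P\times Z_k$, take
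\[
\Phi_{j,\nu}\circ\bigl(g_k+\chi_\nu(\zeta)\,h_k(\zeta,g_k)\,e_j\bigr),\qquad j=j_k.
\]
This is defined because only the $j$-th coordinate has been changed and $\Phi_{j,\nu}$ is entire in that coordinate. It is unimodular because the last coordinate of $g_k$ is $a(\zeta)$ and, for fixed $\zeta$, we have applied a shear to the others. It converges to $G_{k-1}$ near $P\times C_{k-1}$ and to $G_k$ near $P\times C_k$.

Finally, approximate $\log T^*_{m-1}$ by polynomials near $D^+$ and recover $a$ from \eqref{eq tube}. This gives tube maps $\theta^*_\nu$, defined on a fixed neighborhood of $P\times D'$, that converge to $\theta^*$ near $P\times D^+$. Their first $m-2$ coordinates are still $T_i^*v_i$, which are smaller than $\delta$ in absolute value. Since $n\leq m-2$, the maps $\Phi_{m-1,\nu}\circ\theta^*_\nu$ are defined on a fixed neighborhood of $P\times Z_{N+1}$. They converge to $G_N$ near $P\times C_N$.

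Apply Lemma~\ref{lemma gluing} with $A$ the union of the $P\times Z_k$ for even $k$ and $B$ the union for odd $k$. We obtain unimodular maps near $P\times D'$ that converge to $G_0$ on $P\times D$. As $G_0$ was arbitrarily close to $\varphi\circ\theta$, the proof is complete.
\end{proof}

The following statement contains Theorem~\ref{theorem fibered}.

\begin{theorem}\label{theorem fibered strong}
Let $X$ be an elliptic K3 surface, or a primitive symplectic variety of dimension at least $4$ with two distinct Lagrangian fibrations. Then the conclusion of Theorem~\ref{theorem runge} holds for $X^\reg$.
\end{theorem}
\begin{proof}
In dimension at least $4$, Matsushita's theorem and Lemma~\ref{lemma transverse} show that Proposition~\ref{proposition two fibrations} applies outside a proper closed analytic subset of $X^\reg$. So Theorem~\ref{theorem runge} applies.

Let $f\colon X\to\P^1$ be an elliptic K3 surface. We recall why $f$ has a holomorphic section over $\C$; compare \cite{BL00}. There are no multiple fibers, so we can choose a component of multiplicity one in each fiber. The local sections over $\C$ that pass through the chosen components form a torsor under $\sO_\C/\mathcal L$. Here $\sO_\C$ acts by the Hamiltonian flow of $f$, and $\mathcal L$ is the constructible sheaf of periods. Since $H^1(\C,\sO_\C)=0=H^2(\C,\mathcal L)$, this torsor is trivial. The map of Example~\ref{example elliptic} now covers all smooth fibers over $\C$, and Theorem~\ref{theorem runge} applies again.
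\end{proof}

We pass to generic deformations by a category argument, in the spirit of \cite{XZ26}.

\begin{proposition}\label{proposition baire}
Let $\scrY\to S$ be as in Lemma~\ref{lemma deformation}. Suppose that the conclusion of Theorem~\ref{theorem runge} holds for $Y_t$ for a dense set of $t\in S$. Then for all $t$ in a dense $G_\delta$ subset of $S$, there is a surjective unimodular map $\C^m\to Y_t$.
\end{proposition}
\begin{proof}
Let $\scrK_1\subset\scrK_2\subset\cdots$ be an exhaustion of $\scrY$ by compact sets. We construct collections $\scrV_k$ of pairwise disjoint open subsets of $S$ with dense union. Each $V\in\scrV_k$ comes with numbers $R_V,\eps_V>0$ and a continuous family of unimodular maps $F_{V,t}$ to $Y_t$, $t\in V$, defined near $\Delta_{R_V}$. We require the following.
\begin{enumerate}
\item Every holomorphic map to $Y_t$ within distance $2\eps_V$ of $F_{V,t}$ on $\Delta_{R_V}$ has $\scrK_k\cap Y_t$ in its image.
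\item If $k>1$, then $V$ lies in some $V'\in\scrV_{k-1}$, we have $R_V\geq R_{V'}+1$ and $\eps_V\leq\eps_{V'}/2$, and $F_{V,t}$ is within distance $\eps_{V'}$ of $F_{V',t}$ on $\Delta_{R_{V'}}$.
\end{enumerate}
Every non-empty open subset of a given $V'\in\scrV_{k-1}$ contains a non-empty $V$ with such data. To see this, pick a point $t_0$ in it from the dense set. Approximate $F_{V',t_0}$ by a surjective entire unimodular map, choose $R_V$ so large that $\scrK_k\cap Y_{t_0}$ lies in the image of $\Int\Delta_{R_V}$, and apply both parts of Lemma~\ref{lemma deformation}. For $k=1$, start with any surjective entire unimodular map. A maximal disjoint collection of such sets $V$ therefore has dense union $O_k$, and we take it as $\scrV_k$.

The set $\bigcap_kO_k$ is a dense $G_\delta$. A point $t$ in it lies in a unique $V_k\in\scrV_k$ for each $k$. By (2), the maps $F_{V_k,t}$ converge to a unimodular map $\C^m\to Y_t$ that is within distance $2\eps_{V_k}$ of $F_{V_k,t}$ on $\Delta_{R_{V_k}}$ for every $k$. By (1), this map is surjective.
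\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem main}]
Choose the symplectic forms $\sigma_t$ to depend holomorphically on $t\in S$. Another choice only changes the required map by a dilation of $\C^{2n}$. By Proposition~\ref{proposition density} and Theorem~\ref{theorem fibered strong}, the Kuranishi family over $S$ satisfies the hypothesis of Proposition~\ref{proposition baire}.
\end{proof}

Smoothness of $X$ was used only to know that doubly fibered members are dense. The same proof applies to the regular loci in any locally trivial family of primitive symplectic varieties of dimension at least $4$, over a smooth base, in which such members are dense.

\section{Applications and examples}\label{section applications}

\begin{corollary}\label{corollary oka}
Let $Y=X_t$ be one of the manifolds provided by Theorem~\ref{theorem main}. Then the following hold.
\begin{enumerate}
\item The manifold $Y$ is Oka, and it satisfies the conclusion of Theorem~\ref{theorem runge}.
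\item For every Ricci-flat K\"ahler form $\omega$ on $Y$, there are a smooth strictly plurisubharmonic function $u$ on $\C^{2n}$ with $\det(u_{j\bar k})=1$ and a surjective holomorphic local isometry $(\C^{2n},\sqrt{-1}\,\partial\bar\partial u)\to(Y,\omega)$.
\end{enumerate}
\end{corollary}
\begin{proof}
By \cite{ADGWX26}, a manifold is Oka if each of its points is the image of a non-critical point of a holomorphic map from affine space. Together with Theorem~\ref{theorem runge introduction}, this gives (1). For (2), write $F^*\omega=\sqrt{-1}\,\partial\bar\partial u$. Since $\omega^{2n}$ is a constant multiple of $\sigma^n\wedge\bar\sigma^n$ and $F$ is unimodular, $\det(u_{j\bar k})$ is constant. A dilation of $\C^{2n}$ makes the constant equal to $1$.
\end{proof}

Ergodicity gives a weaker conclusion for an explicit class of manifolds, whose periods have full measure. In the terminology of \cite{KL25}, these are the manifolds of rational rank zero.

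\begin{corollary}\label{corollary ergodic}
Let $X$ be an irreducible symplectic manifold with $b_2(X)\geq5$ such that $H^{2,0}(X)\oplus H^{0,2}(X)$ contains no non-zero rational class. Then for every $x\in X$ and every $R$, there is a unimodular map to $X$, defined near $\Delta_R$, that sends $0$ to $x$. In particular, the Kobayashi--Eisenman pseudovolume of $X$ vanishes identically.
\end{corollary}
\begin{proof}
Choose $t_0\in\Def(X)$ and a surjective unimodular map $F\colon\C^{2n}\to X_{t_0}$. By compactness, $F(\Int\Delta_{R_0})=X_{t_0}$ for some $R_0$. Given $R'$, we deform $F$ on $\Delta_{R_0+R'}$ using Lemma~\ref{lemma deformation}. For $t$ near $t_0$, every point of $X_t$ is then the center of a unimodular polydisc of radius $R'$. By Verbitsky's theorem \cite{Ver15,Ver17}, the mapping class group orbit of $X$ is dense in its component of the Teichm\"uller space, so $X_t\cong X$ for some such $t$. This isomorphism identifies $\sigma_t^n$ with $c_t\sigma^n$. Comparing total volumes shows that $|c_t|$ is bounded for $t$ near $t_0$, independently of $R'$. It remains to rescale and let $R'\to\infty$.
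\end{proof}

\begin{example}
Varieties of lines on smooth cubic fourfolds form a locally complete family of polarized irreducible symplectic fourfolds \cite{BD85}. By Theorem~\ref{theorem main}, the variety of lines on a Baire generic cubic fourfold is the image of a unimodular map from $\C^4$. It has Picard rank one and admits no fibration.
\end{example}

\begin{example}
If a K3 surface $\Sigma$ has two distinct elliptic fibrations, then for $n\geq2$ the Hilbert scheme $\Sigma^{[n]}$ and the symmetric product $\Sigma^{(n)}$ have two distinct Lagrangian fibrations. By Theorem~\ref{theorem fibered}, both $\Sigma^{[n]}$ and the space of unordered configurations of $n$ distinct points of $\Sigma$ are unimodular images of $\C^{2n}$.
\end{example}

\begin{example}
Theorem~\ref{theorem runge introduction} is not limited to symplectic manifolds. Let $Y$ be a projective Calabi--Yau manifold with an elliptic fibration $f\colon Y\to\P^{m-1}$ and a section $s$. Over $\C^{m-1}$, the equation $\iota_\xi\Omega=f^*(db_1\wedge\cdots\wedge db_{m-1})$ defines a complete vector field that is tangent to the fibers and preserves $\Omega$. The map $(w,b)\mapsto\exp(w\xi)(s(b))$ is unimodular and covers a dense Zariski open set. Hence there is a unimodular map from $\C^m$ onto all of $Y$.
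\end{example}

\end{document}
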